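# An irreducibility theorem for valuations on convex polytopes

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Hadwiger's theorem lists the continuous rigid motion invariant valuations on convex sets. In [A1] Alesker singled out two problems beyond it: to give up invariance under rotations, and to give up invariance under translations. He solved the second by approximating with *polynomial* valuations, whose leading terms are translation invariant and can be studied by representation theory.

He solved the first in [A2] by the *irreducibility theorem*: the continuous translation invariant valuations of a given degree and parity have no nontrivial closed GL($d$)-invariant subspace. This implies McMullen's conjecture and underlies much of the modern theory; see [H-K] for a recent second proof.

Both results assume continuity, and both conclude with an approximation. Exact questions about polytopes concern identities between indicator functions, dissections and Minkowski sums. They are governed by arbitrary valuations, most of which are discontinuous. The structure of these valuations was studied in [J-T], [Sa], [Mc], [Kh-P], [Mo], and recently in [KKT]; for measurable ones see [Kn]. To our knowledge their invariant subspaces have not been determined. The purpose of this paper is to prove an approximation theorem and an irreducibility theorem with no regularity assumption at all.

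Let $\mathcal V$ be the space of all real valuations on convex polytopes in $\mathbb R^d$, with the topology of pointwise convergence. The first result reduces invariant subspaces to polynomial valuations (Definition 2.2).

**THEOREM A.** *Let $E\subset\mathcal V$ be a closed subspace invariant under translations and positive dilations. Then the polynomial valuations belonging to $E$ are dense in $E$.*

In particular, if $E\ne0$ then $E$ contains a nonzero translation invariant valuation. The universal translation invariant valuation takes values in McMullen's polytope algebra

$$\Pi=\mathbb Z\oplus\bigoplus_{k=1}^d(\Pi_k^+\oplus\Pi_k^-).$$

Here $k$ is the degree of homogeneity and the sign is the parity under $x\mapsto-x$. Let $F_m\Pi_k^\pm$ be the part generated by polytopes of dimension at most $m$. Let $\mathcal V_k^\pm\subset\mathcal V$ consist of the translation invariant valuations with $\varphi(tP)=t^k\varphi(P)$ for all $t>0$ and $\varphi(-P)=\pm\varphi(P)$. The main result is a complete list of the invariant subobjects.

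**THEOREM B.** *Let $1\le k\le d$ and $\epsilon=\pm$.*

(i) *The* GL($d$)*-invariant subgroups of $\Pi_k^\epsilon$ are exactly the groups $F_m\Pi_k^\epsilon$. The quotient $F_m\Pi_k^\epsilon/F_{m-1}\Pi_k^\epsilon$ is irreducible if $k\le m\le d$ and $(-1)^{m-k}=\epsilon$, and is zero otherwise. Every invariant subgroup of $\Pi$ is the direct sum of its intersections with $\mathbb Z$ and the $\Pi_k^\epsilon$.*

(ii) *The closed* GL($d$)*-invariant subspaces of $\mathcal V_k^\epsilon$ are exactly the spaces*

$$\{\varphi\in\mathcal V_k^\epsilon:\ \varphi(P)=0\text{ whenever }\dim P\le m\},\qquad 0\le m\le d.$$

*In particular, the simple translation invariant valuations of degree $k$ form a topologically irreducible representation.*

Thus $\Pi/\mathbb Z$ has finite length $d(d+1)/2$ as a module over the discrete group GL($d$). Degree, parity and dimension account for all of its invariant subgroups. The spaces and topologies differ from those of [A1] and [A2], so Theorems A and B do not contain the theorems proved there. Their advantage is that they give finite identities. By an *affine copy* of a polytope we mean its image under an invertible affine map.

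**THEOREM C.** *Let $P\subset\mathbb R^d$, $d\ge2$, be a $d$-dimensional polytope with a facet which is a simplex and is parallel to no other facet, or let $P$ be a pyramid over a cube. Then for every polytope $Q\subset\mathbb R^d$:*

(i) *the function $1_Q$ is a finite rational linear combination of indicator functions of affine copies of $P$;*

(ii) *there are affine copies $P_i,P_j'$ of $P$ with $Q+P_1+\dots+P_r=P_1'+\dots+P_s'$.*

Necessary and sufficient conditions are given in Section 5. The closest earlier results on (ii), due to Schneider [Sch2] and Alesker [A3], say that such a relation holds for a dense set of convex bodies $Q$.

One consequence is that every continuous piecewise linear function, in any number of variables, is computed exactly by a ReLU network with two hidden layers (Theorem 6.1).

Section 2 collects the results that we quote. The most recent is the irreducibility of the Steinberg representation, due to Putman and Snowden [P-S]. Theorem A is proved in Section 3 and Theorem B in Section 4. Sections 5 and 6 contain the applications, and Section 7 some questions.

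## 2. Preliminaries

Let $V=\mathbb R^d$. Polytopes are convex, compact and nonempty. We write $h_P$ for the support function of $P$, $P_u$ for its face with outer normal $u$, and $N(F,P)$ for its normal cone at a face $F$.

*Definition* 2.1. A function $\varphi$ on polytopes, with values in an abelian group, is a *valuation* if $\varphi(P\cup Q)+\varphi(P\cap Q)=\varphi(P)+\varphi(Q)$ whenever $P\cup Q$ is convex. It is *simple* if it vanishes on polytopes of dimension less than $d$.

Every valuation extends to a homomorphism on the group generated by the functions $1_P$ [Sch1, §6.2]. So $\mathcal V$ is the algebraic dual of the real span $\mathcal I$ of these functions. Taking annihilators is a bijection between the closed subspaces of $\mathcal V$ and all subspaces of $\mathcal I$.

The group ring $\mathbb R[V]$, with basis $[v]$, acts by translations. Its augmentation ideal $I$ is generated by the difference operators $[v]-1$.

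*Definition* 2.2 ([Kh-P]). A valuation is *polynomial* of degree less than $r$ if it is annihilated by $I^r$.

For continuous valuations this agrees with the definition in [A1].

Let $\Pi=\Pi(V)$ be the abelian group generated by symbols $[P]$, subject to the valuation relation and to $[P+v]=[P]$.

**THEOREM 2.3** ([Mc]). *There is a decomposition $\Pi=\mathbb Z\oplus\Pi_1\oplus\dots\oplus\Pi_d$, with $[P]=1+[P]_1+\dots+[P]_d$. Each $\Pi_k$ is a real vector space on which dilation by $t>0$ acts as the scalar $t^k$. Linear maps, invertible or not, and the face maps $P\mapsto P_u$ induce homomorphisms commuting with dilations. Moreover $[P+Q]_1=[P]_1+[Q]_1$, and $[P]_1=[Q]_1$ only if $P$ and $Q$ are translates.*

In particular, an invariant subgroup of $\Pi_k$, or of an invariant subquotient of it, is a real subspace.

Let $F_m\Pi$ be generated by the polytopes of dimension at most $m$. For a subspace $U$ of dimension $m$ put

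$$T_k(U)=\Pi_k(U)/F_{m-1}\Pi_k(U).$$

This is the degree $k$ part of the translational scissors congruence group of $U$. It is zero if $m<k$. We have

$$G_m:=F_m\Pi_k/F_{m-1}\Pi_k=\bigoplus_{\dim U=m}T_k(U).\tag{2.1}$$

Indeed, the summands generate. Taking successive faces along an orthonormal basis of $U^\perp$ gives a map to $T_k(U)$ which is the identity on that summand and zero on the others.

Let $A\subset U$ be a hyperplane with a chosen positive side. Let $P^+,P^-$ be the faces of $P\subset U$ in the two supporting hyperplanes parallel to $A$. Then $\partial_A[P]=[P^+]-[P^-]$ defines a map $\partial_A:T_k(U)\to T_k(A)$.

**THEOREM 2.4** (Jessen–Thorup [J-T], Sah [Sa]). *If $k=\dim U$, volume is an isomorphism $T_k(U)\to\mathbb R$. If $k<\dim U$, an element $z\in T_k(U)$ with $\partial_Az=0$ for all $A$ is zero.*

We also need the description of this theorem by normal cones (cf. [Mc], [Mo], [D, Ch. 4]). For a subspace $W\ne0$, take the real span of the indicator functions of polyhedral cones in $W$, up to null sets of $W$. Let $R(W)$ be its quotient by the span of the cones containing a line. Put

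$$R_p(V)=\bigoplus_{\dim W=p}R(W),\qquad (v_1|\cdots|v_p)=|v_1\wedge\dots\wedge v_p|\,[\operatorname{cone}(v_1,\dots,v_p)].$$

The symbol is zero for dependent vectors. The symbols span $R_p(V)$ and are symmetric. Multiplying one entry by any $t\in\mathbb R$ multiplies the symbol by $t$.

A linear map $g$ acts on $R(W)$ by sending $[C]$ to $[gC]$ times the absolute Jacobian of $g|_W$. It acts by zero if $g|_W$ is not injective. Thus $g(v_1|\cdots|v_p)=(gv_1|\cdots|gv_p)$.

Up to a character of GL($W$), the space $R(W)$ is the Steinberg representation with real coefficients [D, Ch. 3]. The Steinberg representation of a connected reductive group over an infinite field is irreducible over every coefficient field [P-S]. Hence:

**THEOREM 2.5** (Putman–Snowden). *The space $R(W)$ has no* GL($W$)*-invariant subspaces other than $0$ and $R(W)$.*

For $1\le k<d$ and $p=d-k$, the formula

$$H[P]=\sum_{\dim F=k}\operatorname{vol}_k(F)\,[N(F,P)]$$

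defines a linear map $H:T_k(V)\to R_p(V)$. The Hadwiger functionals $\operatorname{vol}_k\circ\,\partial\circ\dots\circ\partial$ factor through $H$. So $H$ is injective by Theorem 2.4. A change of variables gives

$$H(gz)=|\det g|\;(g^{-1})^{\mathsf T}H(z),\qquad g\in\mathrm{GL}(V).\tag{2.2}$$

Taking $g=-1$ in each subspace $U$, we see that $-1$ acts on $G_m$ by $(-1)^{m-k}$.

Let $S$ be a $d$-simplex. Let $n_0,\dots,n_d$ be its outer facet normals, with lengths equal to the facet areas, so that $\sum n_i=0$. Then

$$H[S]=c\sum_{i_1<\dots<i_p}(n_{i_1}|\cdots|n_{i_p}),\qquad c>0.\tag{2.3}$$

For a regular simplex this holds by symmetry, and (2.2) gives the general case. The terms lie in different summands $R(W)$. Therefore a $d$-simplex has nonzero class in every $T_k(V)$, $1\le k\le d$.

## 3. Approximation by polynomial valuations

Let $\Gamma$ be a real vector space. Define dilations of $\mathbb R[V]\otimes\Gamma$ by $D_t([v]\otimes\gamma)=[tv]\otimes\gamma$.

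The next proof combines two known ideas. One is the use of Krull's intersection theorem for spectral synthesis, which goes back to Lefranc [L]. The other is that a dilation invariant ideal not contained in the augmentation ideal is the unit ideal, as in [P-S].

**PROPOSITION 3.1.** *Let $M\subset\mathbb R[V]\otimes\Gamma$ be an $\mathbb R[V]$-submodule stable under $D_t$ for all $t>0$. If $z=\sum_{i=1}^r[v_i]\otimes\gamma_i$ belongs to $M+I^r\otimes\Gamma$, then $z\in M$.*

*Proof.* Choose $y\in M$ with $z-y\in I^r\otimes\Gamma$. There are a finitely generated subgroup $\Lambda\subset V$ and a finite-dimensional $\Gamma_0\subset\Gamma$, containing the $v_i$ and the $\gamma_i$ respectively, such that

$$y\in B\otimes\Gamma_0,\qquad z-y\in\mathfrak m^r\otimes\Gamma_0.$$

Here $B=\mathbb R[\Lambda]$ is a Noetherian ring and $\mathfrak m$ is its augmentation ideal. Put $M_0=\sum_{n\ge1}B\,D_ny\subset M$.

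The substitution $[v]=e^v$ identifies the $\mathfrak m$-adic completion $\hat B$ with the completed symmetric algebra of $\Lambda\otimes_{\mathbb Z}\mathbb R$. Write $y=\sum y_j$ and $z=\sum z_j$ in homogeneous components. Then $D_ny=\sum n^jy_j$.

The submodule $\hat M_0=\hat BM_0$ is closed. Inverting a Vandermonde matrix modulo each power of $\mathfrak m$ shows that it contains every $y_j$. So it contains $z_j=y_j$ for $j<r$. The elements

$$j!\,z_j=\sum_iv_i^j\otimes\gamma_i$$

satisfy the linear recurrence with monic characteristic polynomial $\prod_{i=1}^r(T-v_i)$. Hence all $z_j$ lie in $\hat M_0$, and so do all $D_nz$.

The module $L=\sum_{n\ge1}B\,D_nz$ is finitely generated, and it maps to zero in the completion of $(B\otimes\Gamma_0)/M_0$. By Krull's theorem there is $a\in1+\mathfrak m$ with $aL\subset M_0$.

Write $a=\sum_{i=1}^sa_i[w_i]$. The elements $D_na=\sum a_i[w_i]^n$, $n\ge0$, satisfy the recurrence with characteristic polynomial $\prod(T-[w_i])$, whose constant term is a unit. Therefore $D_0a=1$ lies in the ideal generated by $D_1a,\dots,D_sa$. For $1\le n\le s$ we have

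$$(D_na)(D_{s!}z)=D_n(a\,D_{s!/n}z)\in M.$$

Thus $D_{s!}z\in M$, and so $z\in M$. $\square$

Now let $\Gamma$ be the span of the indicator functions of polyhedral cones in $V$, up to null sets. The following fact is known (cf. [Kh-P]); we recall the reason.

**LEMMA 3.2.** *The formula $\iota(1_P)=\sum_v[v]\otimes1_{N(v,P)}$, where $v$ runs over the vertices of $P$, defines an injective linear map $\iota:\mathcal I\to\mathbb R[V]\otimes\Gamma$. It commutes with translations and positive dilations.*

*Proof.* The value of $\iota(1_P)$ at a generic $u$ is the vertex $[P_u]$. Since $P\mapsto1_{P_u}$ is a valuation, $\iota$ is well defined. Equivariance is clear.

Suppose that $\iota(\sum c_i1_{P_i})=0$. For any $u$, a generic $u'$ close to $u$ satisfies $h_{P_i}(u)=\langle(P_i)_{u'},u\rangle$ for all $i$. So the formal sum $\sum c_i[h_{P_i}(u)]$ vanishes for every $u$.

Fix $x\in V$ and put $\Omega_i=\{u\in S^{d-1}:h_{P_i}(u)<\langle x,u\rangle\}$. Then $\sum c_i1_{\Omega_i}=0$ and $\sum c_i=0$. The set $\Omega_i$ is empty if $x\in P_i$, and is an open polyhedral $(d-1)$-cell otherwise. Applying the Euler characteristic gives $\sum c_i(1-1_{P_i}(x))=0$. Hence $\sum c_i1_{P_i}(x)=0$. $\square$

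*Proof of Theorem* A. Proposition 3.1 applies to $M=\iota(E^\perp)$. Let $f\in\mathcal I\setminus E^\perp$. Then $\iota f\notin M+I^r\otimes\Gamma$ for some $r$. Choose a linear functional which vanishes on this subspace but not on $\iota f$. Its composition with $\iota$ is a polynomial valuation. It lies in $E^{\perp\perp}=E$ and does not vanish on $f$. So the polynomial elements of $E$ have the same annihilator as $E$, and they are dense. $\square$

## 4. Main results: Invariant subgroups of the polytope algebra

We begin with the top quotient of the filtration.

**THEOREM 4.1.** *For $1\le k\le d$, the* GL($V$)*-module $T_k(V)$ is irreducible.*

The idea is to regard $gz$ as a function of the matrix $g$ and to use the *addition* of matrices. This function is a sum of terms, each depending only on the restriction of $g$ to a proper subspace. Finite differences remove such terms one at a time, as in the classical theory of linear functional equations (see [Sz]). The first lemma allows us to use singular matrices.

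**LEMMA 4.2.** *Let $z=\sum_iz_i$ be a finite sum, either in $R_p(V)$ with $z_i\in R(W_i)$, or in $G_m$ with $z_i\in T_k(W_i)$. If $g\in\operatorname{End}V$ is injective on every $W_i$, then $gz$ lies in the subgroup generated by* GL($V$)$z$.

*Proof.* We use induction on $\dim\ker g$. There is nothing to prove if $g$ is invertible. Otherwise choose $0\ne a\in\ker g$ and $w\notin gV$. Choose functionals $\nu_i$ with $\nu_i|_{W_i}=0$ and $\nu_i(a)=1$. For a set $S$ of indices put

$$g_S=g+w\otimes\sum_{i\in S}\nu_i.$$

The element $g_Sz_i$ does not depend on whether $i\in S$. Hence $\sum_S(-1)^{|S|}g_Sz=0$. For $S\ne\emptyset$, the kernel of $g_S$ lies in $\ker g$ and does not contain $a$. So the induction hypothesis applies to every term except $g_\emptyset z=gz$. $\square$

Let $X(V)$ be the real vector space with generators $x_v$, $v\in V$, and relations $x_{tv}=tx_v$, $t\in\mathbb R$. Let $J(V)$ be the kernel of the map $X(V)\to V$, $x_v\mapsto v$. Its elements are the sums $\sum x_{v_i}$ with $\sum v_i=0$. For $p\ge1$, let $Z_p(V)$ be the image of $J(V)^{\otimes p}$ under

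$$X(V)^{\otimes p}\to R_p(V),\qquad x_{v_1}\otimes\dots\otimes x_{v_p}\mapsto(v_1|\cdots|v_p).$$

By (2.3), $H[S]$ is a multiple of the image of $(\sum x_{n_i})^{\otimes p}$. Simplices generate $T_k(V)$, so

$$H(T_k(V))\subset Z_{d-k}(V).\tag{4.1}$$

**LEMMA 4.3.** *If $\dim W\le p$, then $Z_p(W)=0$.*

*Proof.* We may assume that $\dim W=p$. Let $\sum_iv_{si}=0$ for $s=1,\dots,p$. The corresponding element of $Z_p(W)$ is represented by the function

$$\theta=\sum_{i_1,\dots,i_p}|v_{1i_1}\wedge\dots\wedge v_{pi_p}|\;1_{\operatorname{cone}(v_{1i_1},\dots,v_{pi_p})}.$$

Consider its jump at a generic point of a hyperplane with unit normal $n$. Contributions come from facets through that point. Such a facet is spanned by vectors $v_{ti_t}$, $t\ne s$, for some $s$. For fixed $s$ and $(i_t)_{t\ne s}$, the total contribution is

$$\Big|\bigwedge_{t\ne s}v_{ti_t}\Big|\,\sum_i\langle v_{si},n\rangle=0.$$

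So $\theta$ is constant almost everywhere. Since $W$ contains a line, its class is zero. $\square$

For $\nu=(\nu^1,\dots,\nu^p)\in\mathbb R^p$, let $I_\nu\subset\mathbb R[V^p]$ be the ideal generated by the difference operators with steps $(\nu^1w,\dots,\nu^pw)$, $w\in V$. If $\nu$ is a linear combination of $\nu_1,\dots,\nu_r$, then $I_\nu\subset\sum I_{\nu_i}$. Call a function on $V^p$ *degenerate* if it is annihilated by a finite product of ideals $I_\nu$ with $\nu\ne0$. The degenerate functions form a vector space, which is stable under the action of GL($p$) on $V^p=\operatorname{Hom}(\mathbb R^p,V)$.

**LEMMA 4.4.** *Let $\lambda$ be a linear functional on $X(V)^{\otimes p}$. If the function $f(v_1,\dots,v_p)=\lambda(x_{v_1}\otimes\dots\otimes x_{v_p})$ is degenerate, then $\lambda$ vanishes on $J(V)^{\otimes p}$.*

*Proof.* Let $I_{\nu_1}\cdots I_{\nu_r}$ annihilate $f$, where $r\ge1$. An invertible diagonal matrix in GL($p$) multiplies $f$ by a nonzero scalar. So the annihilator $\mathfrak a$ of $f$ is invariant under such matrices. For $1\le s\le rp$ put

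$$\tau_s=\operatorname{diag}(1,s,\dots,s^{p-1}),\qquad \mathfrak a_{si}=I_{\tau_s\nu_i}.$$

Then

$$\mathfrak a\ \supset\ \sum_s\prod_i\mathfrak a_{si}\ \supset\ \prod_\sigma\Big(\sum_s\mathfrak a_{s\sigma(s)}\Big),\tag{4.2}$$

where $\sigma$ runs over all maps $\{1,\dots,rp\}\to\{1,\dots,r\}$.

To check the second inclusion, expand the right side. In each resulting product there is an $s$ for which all of $\mathfrak a_{s1},\dots,\mathfrak a_{sr}$ occur. Otherwise we could choose a missing index $\sigma_0(s)$ for every $s$, and nothing would have been taken from the factor labelled $\sigma_0$.

Every $\sigma$ takes some value $i$ at least $p$ times. By Vandermonde, the corresponding matrices $\tau_s$ span all diagonal matrices. So the corresponding vectors $\tau_s\nu_i$ span a space containing a coordinate vector $e_j$. Hence every factor on the right of (4.2) contains some $I_{e_j}$. It follows that

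$$\mathfrak a\supset(I_{e_1}\cdots I_{e_p})^N\quad\text{for some }N.$$

Let $Y\subset X(V)$ be the image of $I^N\subset\mathbb R[V]$ under $[v]\mapsto x_v$. We have shown that $\lambda$ vanishes on $Y^{\otimes p}$. It remains to prove that $Y\supset J(V)$.

A functional on $X(V)$ vanishing on $Y$ is a function $\psi:V\to\mathbb R$ with $\psi(tv)=t\psi(v)$ whose differences of order $N$ vanish. For $a,b\in V$, the function $(s,t)\mapsto\psi(sa+tb)$ is then a polynomial on $\mathbb Q^2$. It is homogeneous of degree one, so $\psi(a+b)=\psi(a)+\psi(b)$. Thus $\psi$ is linear, and the functional vanishes on $J(V)$. $\square$

**PROPOSITION 4.5.** *Let $1\le p<d$. Every nonzero* GL($V$)*-invariant subspace $\mathcal N\subset Z_p(V)$ is equal to $Z_p(V)$.*

*Proof.* Choose $0\ne z=\sum_{i=0}^rz_i\in\mathcal N$, with $0\ne z_i\in R(W_i)$ and the $W_i$ distinct. Fix a subspace $E\subset V$ of dimension $p+1$. A generic linear map $\pi:V\to E$ is injective on each $W_i$ and maps the $W_i$ to distinct hyperplanes of $E$.

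For *every* linear map $g:E\to V$ we have $g\pi z\in\mathcal N$. If $g$ is injective, this is Lemma 4.2. If not, then $g\pi z\in Z_p(gE)=0$ by Lemma 4.3.

Let $\lambda$ be a linear functional on $R_p(V)$ which vanishes on $\mathcal N$. Then

$$\sum_{i=0}^r\lambda(g\pi z_i)=0\qquad\text{for all }g\in\operatorname{Hom}(E,V).\tag{4.3}$$

Choose $\nu_i\in E^*$ with kernel $\pi W_i$. The $i$-th term of (4.3) is unchanged when $w\otimes\nu_i$ is added to $g$. Apply the difference operators with steps $w_1\otimes\nu_1,\dots,w_r\otimes\nu_r$, where the $w_i\in V$ are arbitrary. Their product annihilates the terms with $i\ge1$, and hence also the term with $i=0$.

Identify $W=\pi W_0$ with $\mathbb R^p$. For $x\in R(W)$ define a function on $\operatorname{Hom}(W,V)=V^p$ by $f_x(g)=\lambda(gx)$. Since $\nu_i|_W\ne0$ for $i\ge1$, we have just shown that $f_{\pi z_0}$ is degenerate.

We have $f_{\gamma x}(g)=f_x(g\gamma)$ for $\gamma\in\mathrm{GL}(W)$. So the elements $x$ with degenerate $f_x$ form a nonzero invariant subspace of $R(W)$. By Theorem 2.5 it is all of $R(W)$. Taking $x=(e_1|\cdots|e_p)$, we find that the function $\lambda(v_1|\cdots|v_p)$ is degenerate. By Lemma 4.4, $\lambda$ vanishes on $Z_p(V)$. Since $\lambda$ was arbitrary, $\mathcal N=Z_p(V)$. $\square$

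*Proof of Theorem* 4.1. For $k=d$ the space is one-dimensional. For $k<d$, let $\mathcal N$ be a nonzero invariant subgroup. By (2.2), (4.1) and Proposition 4.5,

$$H(\mathcal N)=Z_{d-k}(V)\supset H(T_k(V)).$$

Since $H$ is injective, $\mathcal N=T_k(V)$. $\square$

We turn to the other quotients of the filtration.

**THEOREM 4.6.** *For $1\le k\le m\le d$, the* GL($V$)*-module $G_m$ in* (2.1) *is irreducible.*

*Proof.* By Theorem 4.1 we may assume that $m<d$. Let $\mathcal N$ be a nonzero invariant subgroup. By the same theorem applied to $U$, and by transitivity on subspaces, it suffices to find a nonzero element of $\mathcal N$ in a single summand $T_k(U)$.

Take a nonzero element of $\mathcal N$ and project it generically to a space $E$ of dimension $m+1$. We obtain $z=\sum_{i=0}^rz_i$, where $0\ne z_i\in T_k(U_i)$ and the $U_i$ are distinct hyperplanes of $E$. For $e\in E\setminus\bigcup U_i$, let $\pi_e:E\to E/\mathbb Re$ be the projection. Identify its target with a subspace of $V$. By Lemma 4.2, $\pi_ez\in\mathcal N$. Suppose that $\pi_ez=0$ for all such $e$.

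*Case* 1: $k=m$. Let $n_i$ be a unit normal to $U_i$. Then $\sum_i\operatorname{vol}(z_i)\,|\langle n_i,e\rangle|=0$ identically. This is impossible, because the left side is not differentiable at a generic point of $U_0$.

*Case* 2: $k<m$. By Theorem 2.4 there is a hyperplane $A\subset U_0$ with $\partial_Az_0\ne0$. Orient the plane $E/A$. For each $U_i\supset A$ choose $b_i\in U_i\setminus A$, and let it mark the positive side of $A$ in $U_i$. Give $\pi_eA$ the positive side $\det_{E/A}(\,\cdot\,,e)>0$.

If $U_i\not\supset A$, the hyperplane of $U_i$ which maps onto $\pi_eA$ is $A'=U_i\cap(A+\mathbb Re)$. It satisfies $A+A'=A+\mathbb Re$. Only finitely many $A'$ have $\partial_{A'}z_i\ne0$. So these indices do not contribute to $\partial_{\pi_eA}(\pi_ez)$ when $e$ avoids a finite set of hyperplanes. For such $e$ we obtain

$$\sum_{U_i\supset A}\operatorname{sign}\det{}_{E/A}(b_i,e)\;\partial_Az_i=0.$$

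Compare two nearby admissible vectors $e$ on opposite sides of a generic point of $U_0$. Only the sign with $i=0$ changes. Hence $2\,\partial_Az_0=0$, a contradiction. $\square$

It remains to show that consecutive factors of the same parity cannot be split apart.

**LEMMA 4.7.** *Let $k+2\le m\le d$. The natural map $F_{m-2}\Pi\to G_{m-2}$ has no* GL($V$)*-equivariant additive extension $\rho:F_m\Pi\to G_{m-2}$.*

*Proof.* Suppose that $\rho$ exists, and let $\rho_A$ be its component in $T_k(A)$. Brackets will denote classes of convex hulls.

Take an $m$-simplex with vertices $a,a',b,c_1,\dots,c_{m-2}$, and abbreviate the last $m-2$ of them by $c$. For an interior point $v$ of the edge $aa'$, let $S=\operatorname{conv}(v,c)$. Let $A$ be the linear space parallel to $S$. Since $m-2\ge1$, different points $v$ give different spaces $A$. An element of $G_{m-2}$ has finitely many nonzero components, so we can fix $v$ with

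$$\rho_A[a,a',c]=\rho_A[a,a',b,c]=0.$$

The invertible affine maps fixing $S$ pointwise act trivially on $T_k(A)$. They act transitively on pairs of points $x,y$ completing $S$ to an $m$-simplex. So $\alpha=\rho_A[S,x,y]$ and $\beta=\rho_A[S,x]$ do not depend on such $x,y$.

Cutting the two simplices above at $v$ gives

$$0=2\beta-\rho_A[S],\qquad 0=2\alpha-\beta.$$

Cutting $\operatorname{conv}(S,x,y)$ at the midpoint of $xy$ gives $\alpha=2\alpha-\beta$. Therefore $\alpha=\beta=0$ and $\rho_A[S]=0$. But $\rho_A[S]$ is the class of a simplex in $T_k(A)$, and this is nonzero by Section 2. $\square$

*Proof of Theorem* B. Write $F_m^\epsilon=F_m\Pi_k^\epsilon$. Since $-1$ acts on $G_m$ by $(-1)^{m-k}$, the quotient $F_m^\epsilon/F_{m-1}^\epsilon$ is $G_m$ for that parity and zero for the other. Theorem 4.6 gives the assertion about the quotients.

Let $0\ne\mathcal N\subset\Pi_k^\epsilon$ be invariant, and let $m$ be minimal with $\mathcal N\subset F_m^\epsilon$. We show by induction on $m$ that $\mathcal N=F_m^\epsilon$. By irreducibility,

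$$\mathcal N+F_{m-2}^\epsilon=F_m^\epsilon.$$

So we are done if $\mathcal N\supset F_{m-2}^\epsilon$, and in particular if $m-2<k$. Otherwise the induction hypothesis gives $\mathcal N\cap F_{m-2}^\epsilon\subset F_{m-4}^\epsilon$. Then

$$F_m^\epsilon/(\mathcal N+F_{m-4}^\epsilon)\cong F_{m-2}^\epsilon/F_{m-4}^\epsilon=G_{m-2}.$$

Composing with the projection $F_m\Pi\to F_m^\epsilon$ contradicts Lemma 4.7.

Next, the vectors $(1,t,\dots,t^d)$, $t>0$, generate the group $\mathbb Z\oplus\mathbb R^d$. Indeed, a difference of order $j\ge1$ with steps $t_1,\dots,t_j$ has zeros in positions $0,\dots,j-1$ and $j!\,t_1\cdots t_j$ in position $j$. Hence a dilation invariant subgroup of $\Pi$ contains the homogeneous components of its elements, and all real multiples of those of positive degree. If it is also invariant under $-1$, it splits by parity. This proves (i).

Finally, $\mathcal V_k^\epsilon$ is the real algebraic dual of $\Pi_k^\epsilon$. So (ii) follows by taking annihilators. $\square$

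## 5. Applications to dissections and Minkowski sums

Theorems A and B together tell us which single polytopes determine all valuations.

**THEOREM 5.1.** *For a $d$-dimensional polytope $P$ the following are equivalent.*

(a) *Every $1_Q$ is a rational linear combination of indicator functions of affine copies of $P$.*

(b) *A real valuation which vanishes on all affine copies of $P$ is zero.*

(c) *For every $1\le k\le d-1$ and each of the two signs, there is $u\ne0$ such that $[P_u]\pm[P_{-u}]\ne0$ in $T_k(u^\perp)$.*

*Proof.* By duality, (b) is equivalent to (a) with real coefficients. All the functions involved are integer valued, so the coefficients can be chosen rational.

Let $\mathcal N\subset\Pi$ be the invariant subgroup generated by $[P]$. We first show that (b) holds if and only if $\mathcal N=\Pi$. By Theorem B, $\mathcal N$ contains $\mathbb Z$ and $\Pi/\mathcal N$ is a real vector space. If this space is nonzero, a functional on it violates (b).

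Conversely, suppose that the space $E$ of valuations vanishing on the affine copies of $P$ is nonzero. By Theorem A it contains a nonzero polynomial valuation. A nonzero difference of maximal order of this valuation is translation invariant and lies in $E$. So $\mathcal N\ne\Pi$.

Since $P$ has positive volume, $\mathcal N\supset\Pi_d$. By Theorem B, $\mathcal N=\Pi$ if and only if

$$[P]_k\pm[-P]_k\notin F_{d-2}\Pi_k\qquad\text{for }1\le k\le d-1\text{ and both signs}.$$

For $z\in\Pi_k$, let $z_u\in T_k(u^\perp)$ be its image under the face map. We claim that $z\in F_{d-2}\Pi_k$ if and only if all $z_u$ vanish. One direction is clear. If all $z_u$ vanish, then $z\in F_{d-1}\Pi_k$ by Theorem 2.4. The $z_u$ are then its components in $G_{d-1}$, which proves the claim. Finally,

$$([P]_k\pm[-P]_k)_u=[P_u]\pm(-1)^{d-1-k}[P_{-u}]\quad\text{in }T_k(u^\perp).$$

So $\mathcal N=\Pi$ is equivalent to (c). $\square$

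*Proof of Theorem* C. Suppose that a facet $P_u$ is parallel to no other facet and has nonzero class in every $T_k(u^\perp)$, $1\le k\le d-1$. Then $[P_{-u}]=0$ in these groups, so (c) holds. Moreover $P$ itself has nonzero class in every $T_k(V)$, $1\le k\le d$.

This applies when $P_u$ is a simplex. It applies to pyramids over cubes by induction, starting from the triangle. Indeed, a lateral facet of such a pyramid is affinely a pyramid over a cube of one dimension less, and no two facets are parallel.

This proves (i). Apply the valuation $K\mapsto h_K$ to an identity $1_Q=\sum c_i1_{P_i}$. We get $h_Q=\sum c_ih_{P_i}$. Moving the negative terms to the left and absorbing $|c_i|$ into $P_i$ gives (ii). $\square$

Theorem B also compares two arbitrary polytopes. Let $m^+(P)$, respectively $m^-(P)$, be the least $m\ge0$ such that the even, respectively odd, part of $h_P$ is a linear combination of support functions of polytopes of dimension at most $m$.

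**THEOREM 5.2.** *There are affine copies $P_i,P_j'$ of $P$ with $Q+\sum P_i=\sum P_j'$ if and only if $m^+(Q)\le m^+(P)$ and $m^-(Q)\le m^-(P)$.*

*Proof.* By Theorem 2.3, $\Pi_1$ is the space of differences of support functions modulo linear functions. The relation says that $[Q]_1$ lies in the invariant subgroup generated by $[P]_1$. By Theorem B this subgroup is $F_{m^+(P)}\Pi_1^+\oplus F_{m^-(P)}\Pi_1^-$. $\square$

**THEOREM 5.3.** *For $d$-dimensional polytopes $P$ and $Q$ the following are equivalent.*

(a) *There are finite disjoint unions $C,C'$ of affine copies of $P$ such that $Q\sqcup C$ and $C'$ are equidecomposable by translations.*

(b) *In every degree in which all Hadwiger functionals of $P$ vanish, those of $Q$ vanish too.*

*Proof.* By Theorem B, $[P]$ generates in $\bigoplus_kT_k(V)$ the sum of those $T_k(V)$ in which its class is nonzero. So (b) says that $[Q]=[C']-[C]$ for some $C,C'$. By Zylev's theorem (see [Sa]), equality in this group is the same as equidecomposability by translations. $\square$

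## 6. Piecewise linear functions

A continuous function on $\mathbb R^n$ is *piecewise linear* if it is affine on each cell of a finite polyhedral subdivision. A ReLU network with $s$ hidden layers is a composition of $s+1$ affine maps, with $t\mapsto\max(0,t)$ applied coordinatewise between them.

Arora, Basu, Mianjy and Mukherjee [ABMM] showed that $\lceil\log_2(n+1)\rceil$ hidden layers represent every piecewise linear function exactly. Hertrich, Basu, Di Summa and Skutella [HBDS] conjectured that this is optimal. Bakaev, Brunck, Hertrich, Stade and Yehudayoff [BBHSY] lowered the base of the logarithm to $3$, using subdivisions of the simplex and the valuation property of support functions.

The general bounds known to us are logarithmic. The subject is moving quickly, and we claim no priority for the depth bound itself. Here it is one instance of Theorem C.

**THEOREM 6.1.** *Every piecewise linear function on $\mathbb R^n$ is a finite sum*

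$$f=\sum_i\pm\max\big(0,\ \ell_{i0}+|\ell_{i1}|+\dots+|\ell_{in}|\big)$$

*with affine functions $\ell_{ij}$. In particular, it is computed exactly by a ReLU network with two hidden layers.*

*Proof.* Let $\ell=0$ run over the hyperplanes spanned by the walls of the subdivision. Adding a large multiple of $\sum|\ell|$ makes $f$ convex. So $f$ is a difference of two maxima of affine functions. Equivalently,

$$f(x)=h_Q(1,x)-h_{Q'}(1,x)$$

for some polytopes $Q,Q'\subset\mathbb R^{n+1}$.

The pyramid $P=\operatorname{conv}\big(\{0\}\cup(\{1\}\times[-1,1]^n)\big)$ has support function

$$h_P(y)=\max(0,\ y_0+|y_1|+\dots+|y_n|).$$

Apply Theorem C(ii) to $Q$ and $Q'$. This writes $f$ in the required form, up to an affine function $\ell=\max(0,\ell)-\max(0,-\ell)$.

The functions $\ell_{i0}$ and $|\ell_{ij}|$ are linear combinations of the functions $\max(0,\pm\ell_{ij})$, which form the first hidden layer. The outer maxima form the second. $\square$

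*Remark.* For $n\ge2$ one hidden layer does not suffice, as the function $\max(0,x_1,x_2)$ shows (see [HBDS]).

## 7. Open questions

*Question* 1. Can the coefficients in Theorem 5.1(a) be taken to be integers? The proof of Proposition 3.1 uses characteristic zero.

*Question* 2. Which closed spaces of polynomial valuations of bounded degree are invariant under the affine group? By Theorem A, these spaces determine all closed affine invariant subspaces of $\mathcal V$.

*Question* 3. Can $C$ be taken empty in Theorem 5.3?

*Question* 4. How many summands are needed in Theorem C(ii) when $Q$ is a simplex and $P$ is a pyramid over a cube? The proof above gives no estimate.
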